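\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\title[Non-uniqueness for the singular porous media equation]{On the non-uniqueness of smooth solutions to the singular incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\vv{\boldsymbol{v}}
\def\eps{\varepsilon}
\def\tilde{\widetilde}
\def\hat{\widehat}
\DeclareMathOperator{\ad}{ad}
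\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
The singular incompressible porous media equation is the active scalar equation whose velocity is given by Darcy's law composed with a derivative of order $\beta$. We prove that for $0<\beta<1$ its $C^\infty$ solutions on the torus are not determined by their initial data. Every real analytic datum which depends on the horizontal variable gives rise to a continuum of solutions that are smooth in space and time, with no external force. In contrast, uniqueness holds when the datum depends only on the vertical variable. The non-unique solutions come from a convex integration scheme which converges in $C^\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the uniqueness of classical solutions for a singular version of the incompressible porous media equation. The equation is known to be ill-posed in Sobolev spaces, in the sense that solutions do not depend on the data in a Lipschitz way. We show that the data do not determine the solution at all, even if they are analytic and the solution is required to be $C^\infty$.

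The singular incompressible porous media (SIPM) equation was introduced by Friedlander, Gancedo, Sun and Vicol~\cite{FGSV}. For a density $\rho(x,t)$ on $\TT^2=(\RR/2\pi\ZZ)^2$ it reads
\begin{align}
&\partial_t\rho+\vv\cdot\nabla\rho=0,\label{transport}\\
&\vv=-\nabla(-\Delta)^{-1}\partial_2\Lambda^\beta\rho-(0,\Lambda^\beta\rho),\label{darcy}
\end{align}
where $\Lambda=(-\Delta)^{1/2}$ and $0<\beta\le2$. We set $\nabla^\perp=(-\partial_2,\partial_1)$, $\{f,g\}=\nabla^\perp f\cdot\nabla g$, and
\[
K=\partial_1\Lambda^{\beta-2},\qquad Q=-\partial_1K.
\]
The symbols of these operators are $K(k)=ik_1|k|^{\beta-2}$ and $k_1^2|k|^{\beta-2}$, with value $0$ at $k=0$. Then $\vv=\nabla^\perp K\rho$, and \eqref{transport}--\eqref{darcy} becomes
\begin{equation}\label{SIPM}
\partial_t\rho+\{K\rho,\rho\}=0,\qquad \rho(\cdot,0)=\rho_0.
\end{equation}
For $\beta=0$ this is the usual porous media equation. Its smooth solutions exist locally and are unique~\cite{CGO}, and finite time singularities have recently been constructed, first with a source~\cite{CMZ,ABC} and then without one~\cite{Dai,Zheng}. Non-uniqueness is known for weak solutions of low regularity~\cite{CFG,Shvydkoy,IV}.

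When the velocity is more singular than the scalar, the parity of the constitutive law matters. For the singular quasi-geostrophic equation the symbol is odd, and local well-posedness in Sobolev spaces survives~\cite{CCCGW}. The symbol in \eqref{darcy} is even. It was proved in~\cite{FGSV} that \eqref{SIPM} is Lipschitz ill-posed in Sobolev spaces near the steady states $\sin(ax_2)$, as is the magneto-geostrophic equation~\cite{FV}, while for $0<\beta<1$ the contour equation of a stable patch is locally well-posed. For $0<\beta<1$, Friedlander, Suen and Wang~\cite{FSW} obtained local existence and uniqueness in the Gevrey classes of order $1\le s<1/\beta$. These results leave open whether two smooth solutions with the same datum must agree. Unstable eigenvalues do not decide this question, since they amplify only a perturbation which is already present.

We answer it for $0<\beta<1$ and all analytic data (Theorems~\ref{thm:main} and~\ref{thm:unique}):
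\begin{quote}
\emph{A real analytic datum $\rho_0$ has a unique local $C^\infty$ solution if and only if it is stratified, that is, $\partial_1\rho_0\equiv0$. Otherwise it has a continuum of $C^\infty$ solutions, no two of which agree on any initial time interval.}
\end{quote}
The solutions may also be made to branch at a later time. For instance, the steady shear flow $\rho=\sin x_1$ may persist for a while and then begin to change, without a force and without any loss of smoothness. The unstable states $\sin(ax_2)$ of~\cite{FGSV} cannot do so. Our construction relies on a well-posedness class containing cutoff functions, and it does not cover $\beta\ge1$.

Non-uniqueness of smooth solutions to analytic nonlinear Cauchy problems was discovered by M\'etivier~\cite{Metivier}, in examples designed to disprove a nonlinear Holmgren theorem; see also~\cite{Hormander00}. Here the equation is given in advance, and the datum is arbitrary. For the Navier--Stokes equations, non-unique solutions which are smooth after the branching time were constructed in~\cite{CP,CDP}, by means of a cascade from infinite frequency. Those solutions are unbounded near the branching time, whereas all derivatives of ours are bounded.

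The mechanism is as follows. A short wave whose wave vector $k$ is carried by the flow grows at the rate $k_1(k^\perp\cdot\nabla\rho)|k|^{\beta-2}$. Where $\partial_1v_2\,\partial_1\rho<0$, this rate changes from positive to negative as $k$ turns through the vertical direction. Every non-stratified density has such a region. There the linearized equation has approximate solutions of frequency $\lambda$ with envelope $\exp(-c\lambda^\beta(t-t_0)^2)$, which we call pulses. A pulse can be switched on and off at a cost smaller than any power of $\lambda^{-1}$. While it lasts it smears the density horizontally, and this changes the mean stream function by $-Qb$, where $b\ge0$ is proportional to its squared amplitude. We use this effect to cancel errors. The obstructions to doing so are the sign of $b$, the degeneracy of $Q$ and the non-locality of $K$. All three leave only remainders of Gevrey class, which we remove at the end by a fixed point argument.

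Several ingredients have a history. The pulses are quasimodes of the kind found by H\"ormander~\cite{Hormander60}. Cancelling an error by the self-interaction of faster oscillations is the method of Nash~\cite{Nash} and of De Lellis and Sz\'ekelyhidi~\cite{DS}; see~\cite{IV} for active scalars and transported phases. Repeating the correction at a fixed frequency goes back to K\"all\'en~\cite{Kallen}, and concentration in time with temporal correctors is used in~\cite{CL}. Oscillatory expansions of high order are central to the blow-up constructions cited above, and oscillations cancel a residual stress in the forced Navier--Stokes construction~\cite{OpenAI}.

Section~\ref{sec:non} contains the construction of the non-unique solutions. In Section~\ref{sec:unique} we prove uniqueness for stratified data, for all $0<\beta\le2$, by a Carleman estimate. The appendix contains the Gevrey-class and kernel estimates needed in Section~\ref{sec:non}.

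\section{Non-uniqueness of smooth solutions for the SIPM equation}\label{sec:non}

Throughout this section $0<\beta<1$, and $\rho_0$ is real analytic with $\partial_1\rho_0\not\equiv0$. We first locate a region in which pulses exist. We then study the linearized equation there, and finally pass to the nonlinear problem.

\subsection{The Gevrey solution and the main theorem}

Fix $\beta<\gamma<\gamma'<1$, and write $\langle k\rangle=(1+|k|^2)^{1/2}$. A \emph{Gevrey bump} is a nonnegative compactly supported function whose derivatives of order $n$ are bounded by $C^{n+1}n!^{1/\gamma'}$. The symbol $\partial^\alpha$ always denotes a spatial derivative. We use the norms
\[
\|f\|_{\cG}=\sup_{k\in\ZZ^2}e^{2\langle k\rangle^\gamma}|\hat f(k)|,\qquad
[F]=\max_{j\le1}\ \operatorname*{ess\,sup}_{0\le t\le T}\|\partial_t^jF(t)\|_{\cG},
\]
and, for $m\ge1$,
\[
\|f\|_m=\max\big\{\|\partial_t^j\partial^\alpha f\|_{L^\infty(\TT^2\times[0,T])}:\ j\le1,\ j+|\alpha|\le m\big\}.
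\]
Continuity of maps between functions refers to the topology of $C([0,T];C^\infty(\TT^2))$. The next lemma is a forced version of the local theory in~\cite{FSW}, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:gevrey}
There is $T>0$ such that for every real $F$ with $[F]\le1$ the problem
\[
\partial_t\rho+\{K\rho+F,\rho\}=0,\qquad\rho(\cdot,0)=\rho_0,
\]
has a solution $\rho^F$ on $[0,T]$, depending continuously on $F$. If $\bar\rho$ denotes the solution for $F=0$, then
\begin{equation}\label{eq:gevrey}
|\hat{\rho^F}(k,t)|\le C_0e^{-|k|^\gamma/2},\qquad\|\rho^F-\bar\rho\|_m\le C_m\sup_t\|F\|_{\cG}\quad(m\ge1),
\end{equation}
and $\rho^F=\bar\rho$ on any interval $[0,t_0]$ on which $F=0$. The adjoint linearized equation
\begin{equation}\label{eq:adjoint}
\partial_t\Theta+\{K\bar\rho,\Theta\}+K\{\bar\rho,\Theta\}=0
\end{equation}
has a smooth solution on $[0,T]$ whenever $\Theta(\cdot,0)$ is a trigonometric polynomial.
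\end{lemma}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\beta<1$, and let $\rho_0$ be real analytic with $\partial_1\rho_0\not\equiv0$. There is $T>0$ such that the following hold for all $0\le t_0<t_1\le T$.
\begin{enumerate}
\item[(a)] There is a solution $\rho\in C^\infty(\TT^2\times[0,T])$ of \eqref{SIPM} with $\rho=\bar\rho$ on $[0,t_0]$ and $\rho(\cdot,t)\ne\bar\rho(\cdot,t)$ for every $t\in[t_1,T]$.
\item[(b)] There is a continuum of solutions $\rho\in C^\infty(\TT^2\times[0,T])$ of \eqref{SIPM}, all equal to $\bar\rho$ on $[0,t_0]$, no two of which agree on any interval $[t_0,t']$ with $t'>t_0$.
\end{enumerate}
Given $m$ and $\eps>0$, these solutions may be chosen so that $\|\rho-\bar\rho\|_m\le\eps$.
\end{theorem}

We write $\psi^F=K\rho^F+F$ and $\bar\psi=K\bar\rho$. The hypothesis $\partial_1\rho_0\not\equiv0$ enters through the next lemma. Note that \eqref{SIPM} is invariant under translations and under $x_1\mapsto-x_1$.

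\begin{lemma}\label{lem:nondeg}
After a translation, possibly a reflection, and a decrease of $T$, there are $r,s_*,c_0,\eps_0\in(0,1)$ and an even Gevrey bump $\varpi$ supported in $(-r,r)$, of integral one, with the following property. If $(\psi,\rho)$ is within $2\eps_0$ of $(\bar\psi,\bar\rho)$ in $L^\infty_tC^2_x$, then for $|x_1|\le r+s_*$, $|x_2|\le s_*$ and $0\le t\le T$:
\begin{enumerate}
\item[(i)] $\partial_1\rho\ge c_0$ and $\omega:=-\partial_1^2\psi\,\partial_1\rho\ge c_0$;
\item[(ii)] the Gram matrix in $L^2(\varpi(x_1)dx_1)$ of the functions $\partial_1\psi$, $x_1\partial_1\psi$, $1$, $x_1$, $\partial_1\rho$ is at least $c_0\,\mathrm{Id}$.
\end{enumerate}
Moreover, \eqref{eq:adjoint} has a real smooth solution $\Theta$ such that $\Psi=\{\bar\rho,\Theta\}$ satisfies $Q\Psi\ge c_0$ on the same set.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nondeg}]
First let $t=0$ and $(\psi,\rho)=(K\rho_0,\rho_0)$. We have $\int\omega\,dx=\int\partial_1\rho_0\,Q\partial_1\rho_0\,dx>0$. After a translation we may thus assume that $\int\omega(x_1,0)\,dx_1>0$ and $\omega(0)>0$. After a reflection we also have $\partial_1\rho_0(0)>0$.

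Suppose that
\[
a_1+a_2x_1+(a_3+a_4x_1)\partial_1\psi+a_5\partial_1\rho=0
\]
on an interval of the line $x_2=0$. By analyticity this holds for all $x_1\in\RR$, and periodicity gives $a_2+a_4\partial_1\psi=0$. Since $\partial_1^2\psi(0)\ne0$, we get $a_2=a_4=0$. Averaging gives $a_1=0$. Multiplying by $\partial_1^2\psi$ and integrating over a period gives $a_5\int\omega(x_1,0)\,dx_1=0$. Hence $a_5=0$, and then $a_3=0$. The five functions are therefore independent on every interval of this line.

Next choose $k\in\ZZ^2$ with $k_1\ne0$ and $k\cdot\nabla^\perp\rho_0(0)\ne0$. Expanding $\rho_0$ in Fourier series, we find
\[
\lim_{n\to\infty}n^{-1-\beta}\big(Q\{\rho_0,e^{ink\cdot x}\}\big)(0)=ik_1^2|k|^{\beta-2}\,k\cdot\nabla^\perp\rho_0(0)\ne0.
\]
So there is a real trigonometric polynomial $\Theta(\cdot,0)$ with $Q\Psi(0,0)>0$. The lemma follows by continuity, choosing first $r$, then $\varpi$, and then $c_0,s_*,T,\eps_0$.
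\end{proof}

Until Section~\ref{sec:fixed} we fix $t_*\in(0,T)$ and $s_0>0$ with $3s_0<\min\{s_*,t_*,T-t_*\}$, and we work in the boxes
\[
\Omega_s=\{(x,t):|x_1|\le r+s,\ |x_2|\le s,\ |t-t_*|\le s\},\qquad s_0\le s\le3s_0.
\]

\subsection{Truncation of the constitutive law and area-preserving deformations}

One step of the construction depends on an integer $N\ge20$ and on an integer $\ell$, which is taken large in terms of $N$. With $\kappa=\lceil18/\beta\rceil$ we set
\begin{equation}\label{eq:param}
\begin{gathered}
\lambda=\ell^\kappa,\qquad\tau=\lambda^{-\beta/2}\le\ell^{-9},\qquad\nu=\ell^8,\qquad\delta=(\log\log\ell)^{-3},\\
N'=4\kappa(N+1)+1,\qquad p=\kappa N',\qquad M=M(N)=2\kappa N'+2N.
\end{gathered}
\end{equation}
The error to be removed has size $\lambda^{-N}$ and frequency $\ell$. The pulses have frequency $\lambda$ and duration $\tau$, and they are repeated at the rate $\nu$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\beta$, $\rho_0$, $s_0$, $N$ and the order of the derivatives or weights involved. They do not depend on $\ell$, and the constants in a conclusion depend on the given functions only through the constants in the hypotheses.

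For $0<a<2$ let $c_a|x|^{a-2}$ be the kernel of $\Lambda^{-a}$ on $\RR^2$. Let $\chi_0$ be a radial Gevrey bump, supported in the unit disc and equal to one near the origin. We define $I_a$ to be the convolution with $c_a|x|^{a-2}\chi_0(x/\delta)$, and
\[
K_\delta=\partial_1I_{2-\beta}.
\]
The kernels of $I_a$ and $K_\delta$ are supported in $|x|\le\delta$. They are bounded in $L^1$, in the case of $K_\delta$ because $\beta<1$. The truncation errors are of Gevrey class, by the following lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:tails}
For every $\alpha$,
\[
\|(K-K_\delta)\partial^\alpha f\|_{\cG}+\|(1+\Delta I_{2-\beta}I_\beta)\partial^\alpha f\|_{\cG}\lesssim\ell\|f\|_{L^\infty}.
\]
Every coordinate rectangle in $[-2,2]^2$ has a cutoff $0\le\chi\le1$, equal to one on it and supported in its $\delta$-neighborhood, with $|\partial^\alpha\chi|\lesssim\ell^{|\alpha|}$ and $\|K_\delta\partial_1\chi^2\|_{\cG}\lesssim\ell$.
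\end{lemma}

We say that $\psi$ \emph{transports} $\rho$ if $\partial_t\rho+\{\psi,\rho\}=0$. Our approximate solutions satisfy this exactly, so that the error lies in the relation $\psi=K\rho$. Given a real function $h(x,t)$, let $\Phi_z$, $0\le z\le1$, be the flow of $\nabla^\perp h(\cdot,t)$ with $t$ frozen, and set
\begin{equation}\label{eq:deform}
\rho_z=\rho\circ\Phi_z,\qquad\psi_z=\psi\circ\Phi_z-\int_0^z(\partial_th)\circ\Phi_{z'}\,dz',\qquad(\psi',\rho')=(\psi_z,\rho_z)|_{z=1}.
\end{equation}
Then $\partial_z\rho_z=\{h,\rho_z\}$ and $\partial_z\psi_z=\{h,\psi_z\}-\partial_th$. By the Jacobi identity, $Y=\partial_t\rho_z+\{\psi_z,\rho_z\}$ solves $\partial_zY=\{h,Y\}$. Hence $\psi'$ transports $\rho'$ if $\psi$ transports $\rho$. The two pairs agree outside the support of $h$.

Let $D_t=\partial_t+\{\psi,\cdot\}$ and $\ad_h=\{h,\cdot\}$. The change in $K_\delta\rho-\psi$ is
\begin{equation}\label{eq:F}
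\cF(h)=K_\delta(\rho'-\rho)-(\psi'-\psi)=\int_0^1(D_th)\circ\Phi_z\,dz+K_\delta(\rho\circ\Phi_1-\rho).
\end{equation}
Its Taylor polynomial of degree $N'$ is $\cF_*(h)=\sum_{k=1}^{N'}\cF_k(h,\dots,h)$, where
\[
\cF_k(h_1,\dots,h_k)=\frac1{k!}\Big(\ad_{h_1}\cdots\ad_{h_{k-1}}D_th_k+K_\delta\ad_{h_1}\cdots\ad_{h_k}\rho\Big),
\]
and the remainder is
\begin{equation}\label{eq:taylor}
\cF(h)-\cF_*(h)=\int_0^1\frac{(1-z)^{N'}}{N'!}\Big((\ad_h^{N'}D_th)\circ\Phi_z+K_\delta\big((\ad_h^{N'+1}\rho)\circ\Phi_z\big)\Big)dz.
\end{equation}
The linear part of $\cF$ is the operator
\[
Ph=D_th+K_\delta\{h,\rho\}.
\]
These formulas do not require $\psi$ to transport $\rho$.

\subsection{Pulses for the linearized equation}\label{sec:pulses}

In Sections~\ref{sec:pulses} and~\ref{sec:cancel} we fix $s\in[s_0,2s_0]$ and a pair $(\psi,\rho)$ with
\begin{equation}\label{eq:standing}
\|(\psi,\rho)-(\bar\psi,\bar\rho)\|_{L^\infty_tC^2_x}\le\tfrac32\eps_0,\qquad\|\partial^\alpha\psi\|_5+\|\partial^\alpha\rho\|_5\lesssim\ell^{|\alpha|}\quad\text{for all }\alpha.
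\end{equation}
A function is \emph{localized} if it is supported in $\Omega_{s+C\delta}$, for a constant $C$ depending only on $N$. Lemma~\ref{lem:nondeg} applies on this box.

The time intervals $[j/\nu,(j+1)/\nu]$ are called \emph{cells}. We divide each cell into $p$ equal \emph{slots}, of \emph{types} $0,\dots,p-1$. For a slot $J$ with center $t_J$ we put
\[
\sigma=(t-t_J)/\tau,\qquad\omega_J=\omega(\cdot,t_J).
\]
Let $0\le\zeta_J\le1$ be a smooth cutoff supported in $J$ and equal to one on its middle half, with $|\partial_t^j\zeta_J|\lesssim\nu^j$. On the part of $J$ where $\zeta_J\ne1$ we have $|\sigma|\gtrsim\ell$. We define the phase $\phi=\phi_J$ on $J$ by
\[
D_t\phi=0,\qquad\phi(x,t_J)=x_2.
\]
Since $\phi-x_2$ is periodic and $\lambda\in\NN$, the function $e^{i\lambda\phi}$ is defined on $\TT^2$. Differentiating the transport equation and using \eqref{eq:standing}, we obtain on $J$
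\begin{equation}\label{eq:phase}
|\partial_t^j\partial^\alpha\nabla\phi|\lesssim\ell^{|\alpha|}\quad(j\le2),\qquad|\partial_t\phi|+|\partial_t^2\phi|\lesssim1,\qquad|\nabla\phi|\ge\tfrac12.
\end{equation}

\begin{definition}\label{def:classes}
We write $f\in\cS(\eta)$ if $f$ is localized and
\[
|\partial_t^j\partial^\alpha f|\lesssim\eta\,\tau^{-j}\ell^{|\alpha|}\qquad\text{for }j\le1\text{ and all }\alpha.
\]
We write $f\in\cS_J(\eta)$ if moreover $f$ vanishes for $t\notin J$, and the bounds hold with an extra factor $\langle\sigma\rangle^{-L}$ for every $L$. The class $\cW(\eta)$ consists of the waves
\[
\sum_J\sum_{0<|n|\le C}A_{J,n}e^{in\lambda\phi_J},\qquad A_{J,n}\in\cS_J(\eta)\text{ uniformly in }J,
\]
and $\cA(\eta)=\cS(\eta)+\cW(\eta)$. A superscript $+$ means that the bounds also hold for $j=2$.
\end{definition}

An element of $\cA(\eta)$ always comes with a given decomposition, and we call its component in $\cS(\eta)$ its \emph{mean}. We write $f=g+\cS(\eta)$ for $f-g\in\cS(\eta)$, and similarly for the other classes. The action of $K_\delta$ on waves is described by the next lemma, also proved in Appendix~\ref{app}.

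\begin{lemma}\label{lem:wkb}
If $A\in\cS_J(\eta)$ and $n\ne0$ is fixed, then
\[
e^{-in\lambda\phi}K_\delta(Ae^{in\lambda\phi})=K(n\lambda\nabla\phi)A+\cS_J(\lambda^{\beta-2}\ell\eta).
\]
\end{lemma}

Thus $K_\delta$ preserves $\cA(\eta)$, and so does multiplication by $\nabla\psi$ or $\nabla\rho$. A spatial derivative maps $\cA(\eta)$ to $\cA(\lambda\eta)$, and $D_t$ maps $\cA^+(\eta)$ to $\cA(\lambda\eta)$. Since different slots do not overlap, $\cA(\eta)\cA(\eta')\subset\cA(\eta\eta')$. It follows that
\begin{equation}\label{eq:multi}
h_j\in\cA^+(\eta_j)\quad\Longrightarrow\quad\cF_k(h_1,\dots,h_k)\in\cA\Big(\prod_{j=1}^k\lambda^2\eta_j\Big).
\end{equation}
These operations are local in time, and the harmonic indices $n$ of the factors add.

\begin{lemma}\label{lem:pulse}
Let $P'$ be a real linear operator such that $P'-P$ maps $\cS_J^+(\eta)e^{in\lambda\phi}$ into $\cS_J(\eta)e^{in\lambda\phi}$ for all $\eta>0$ and $n\neq0$. Fix $L>0$.
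\begin{enumerate}
\item[(a)] For $B\in\cS_J(\eta)$ and $n\ne0$ there is $A\in\cS_J^+(\tau\eta)$ with
\[
P'(Ae^{in\lambda\phi})=\big(B+\cS_J(\lambda^{-L}\eta)\big)e^{in\lambda\phi}.
\]
\item[(b)] Let $a_J(x)$ be real with $|\partial^\alpha a_J|\lesssim\theta\ell^{|\alpha|}$, and assume that
\begin{equation}\label{eq:gauss}
A_J^0=a_J\zeta_Je^{-\omega_J\sigma^2/2}
\end{equation}
is localized. There is $A=A_J^0+\cS_J^+(\tau\ell\theta)$ such that the pulse $w=2\operatorname{Re}(Ae^{i\lambda\phi})$ satisfies $P'w\in\cW(\lambda^{-L}\theta)$. Up to errors in $\cS_J(\lambda^2\theta^2\ell^2\tau)$, the mean of $\{w,D_tw\}$ is zero and the mean of $\frac12\{w,\{w,\rho\}\}$ is $\partial_1b_J$, where
\begin{equation}\label{eq:bJ}
b_J=\lambda^2\,\partial_1\rho(\cdot,t_J)\,(A_J^0)^2\ge0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pulse}]
Let $A\in\cS_J^+(\eta)$. We have $D_t\phi=0$ and
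\[
\{Ae^{in\lambda\phi},\rho\}=\big(in\lambda\{\phi,\rho\}A+\{A,\rho\}\big)e^{in\lambda\phi}.
\]
Hence Lemma~\ref{lem:wkb} gives
\[
e^{-in\lambda\phi}P'(Ae^{in\lambda\phi})=\partial_tA-|n\lambda|^\beta\,\partial_1\phi\,|\nabla\phi|^{\beta-2}\{\phi,\rho\}A+\cS_J(\ell\eta).
\]
At $t=t_J$ we have $\nabla\phi=(0,1)$, $\partial_t\partial_1\phi=-\partial_1^2\psi$ and $\{\phi,\rho\}=-\partial_1\rho$. By \eqref{eq:standing} and \eqref{eq:phase},
\[
-\partial_1\phi\,|\nabla\phi|^{\beta-2}\{\phi,\rho\}=\omega_J(t-t_J)+E,\qquad|\partial_t^j\partial^\alpha E|\lesssim|t-t_J|^{2-j}\ell^{|\alpha|}\quad(j\le1).
\]
Since $\lambda^\beta=\tau^{-2}$, we conclude that
\begin{equation}\label{eq:model}
e^{-in\lambda\phi}P'(Ae^{in\lambda\phi})=\tau^{-1}\big(\partial_\sigma+|n|^\beta\omega_J\sigma\big)A+\cS_J(\ell\eta).
\end{equation}

Given $B\in\cS_J(\eta)$, regarded as a function of $(x,\sigma)$, we set
\[
A=\tau\zeta_J\int_0^\sigma e^{-|n|^\beta\omega_J(\sigma^2-\sigma'^2)/2}B(x,\sigma')\,d\sigma'.
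\]
Recall that $\omega_J\ge c_0$ on the support of $B$. For $|\sigma'|\le|\sigma|/2$ the exponential is at most $e^{-3c_0\sigma^2/8}$. For the remaining $\sigma'$ it is at most one, and $B$ decays faster than any power of $\sigma$. A spatial derivative of the exponential costs $\ell\langle\sigma\rangle^2$, and time derivatives are computed from the differential equation. Thus $A\in\cS_J^+(\tau\eta)$. The errors caused by $\zeta_J$ are supported in $|\sigma|\gtrsim\ell$, so they gain any power of $\ell^{-1}$. By \eqref{eq:model}, $A$ solves the equation in (a) with an error in $\cS_J(\tau\ell\eta)$. As $\tau\ell\le\ell^{-8}$, finitely many repetitions prove (a). This construction commutes with complex conjugation.

For (b), note that $A_J^0\in\cS_J^+(\theta)$, and that $P'(A_J^0e^{i\lambda\phi})\in\cS_J(\ell\theta)e^{i\lambda\phi}$ by \eqref{eq:model}. Part (a), with $L+1$ in place of $L$, provides $A$. A direct computation shows that for any amplitude $B$ the mean of $\{w,2\operatorname{Re}(Be^{i\lambda\phi})\}$ is
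\[
2\operatorname{Re}\{A,\overline B\}-2\lambda\{\phi,\operatorname{Im}(A\overline B)\}.
\]
For $B=D_tA$ this lies in $\cS_J(\lambda\ell\theta^2/\tau)$, which suffices because $\lambda\tau^2\ge1$. For $B=i\lambda\{\phi,\rho\}A+\{A,\rho\}$ it equals
\[
2\lambda^2\{\phi,\{\phi,\rho\}|A|^2\}+\cS_J(\lambda\ell^2\theta^2).
\]
Here we replace $\nabla\phi$ and $\nabla\rho$ by their values at $t_J$, and $A$ by $A_J^0$. The error lies in $\cS_J(\lambda^2\theta^2\ell^2\tau)$. Since $\{x_2,\cdot\}=-\partial_1$, what remains is $2\partial_1b_J$.
\end{proof}

\subsection{Cancellation of a slowly varying error}\label{sec:cancel}

By Lemma~\ref{lem:pulse}, pulses contribute to $\cF$ a term $K_\delta\partial_1b=\partial_1^2I_{2-\beta}b$ with $b\ge0$. Such a term has two vanishing moments on each horizontal line. The next lemma shows that $P$ supplies these moments, and that the sign of $b$ costs only a Gevrey remainder.

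\begin{lemma}\label{lem:mean}
Let $R\in\cS(\eta)$ be real, fix a type $i$, and put $\theta=\lambda^{-1}(\ell^5\eta/\nu\tau)^{1/2}$. There are $g\in\cS^+(\eta)$, a localized $G$ with $[G]\lesssim\lambda\eta$, and amplitudes $a_J\ge0$ as in Lemma~\ref{lem:pulse}(b) for the slots of type $i$, such that $b^*=\sum_Jb_J$ satisfies
\begin{equation}\label{eq:mean}
Pg+K_\delta\partial_1b^*=R+G+\cS(\eta/\ell).
\end{equation}
Moreover $\iint b^*\,dx\,dt\gtrsim\ell^5\eta$. If the cell of $J$ contains $t_*$, then $a_J\gtrsim\theta$ for $|x|\le s_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
We use repeatedly that $P-\partial_t$ maps $\cS(\eta)$ into $\cS(\ell\eta)$.

\emph{Smoothing in time.} Let a tilde denote mollification in $t$ at the scale $\ell^{-2}$, and let $\tilde P$ be the operator $P$ built from $(\tilde\psi,\tilde\rho)$. Let $\tilde\cS(\eta)\subset\cS^+(\eta)$ be the class of localized $f$ with $|\partial_t^j\partial^\alpha f|\lesssim\eta\ell^{2j+|\alpha|}$ for all $j$ and $\alpha$. Then $\tilde R\in\tilde\cS(\eta)$. The function $g^1=\int_0^t(R-\tilde R)\,dt'$ is the convolution of $R$ in time with a bounded kernel supported in $|t|\le\ell^{-2}$. Hence
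\begin{equation}\label{eq:g1}
g^1\in\cS^+(\eta\ell^{-2}),\qquad Pg^1=R-\tilde R+\cS(\eta/\ell).
\end{equation}

\emph{The two moments.} Let $u_1,\dots,u_5$ be the functions in Lemma~\ref{lem:nondeg}(ii) for $(\tilde\psi,\tilde\rho)$, in that order, and let $U(x_2,t)$ be their Gram matrix. The functions $g_a=\varpi(x_1)\sum_c(U^{-1})_{ac}u_c$ satisfy $\int g_au_c\,dx_1=1$ if $a=c$, and $\int g_au_c\,dx_1=0$ otherwise. Consider
\[
g^2=y_1(x_2,t)g_1+y_2(x_2,t)g_2.
\]
On each horizontal line $g^2$ is orthogonal to $1$, $x_1$ and $\partial_1\tilde\rho$. We write
\[
\tilde Pg^2=\partial_tg^2+\partial_2(g^2\partial_1\tilde\psi)-\partial_1(g^2\partial_2\tilde\psi)+\partial_1I_{2-\beta}\{g^2,\tilde\rho\}.
\]
Since $\int\{g^2,\tilde\rho\}\,dx_1=-\partial_2\int g^2\partial_1\tilde\rho\,dx_1=0$ for all $x_2$, the function $I_{2-\beta}\{g^2,\tilde\rho\}$ also has zero integral on each horizontal line. Therefore, with $d_a=\int g_a\partial_2\tilde\psi\,dx_1$,
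\begin{equation}\label{eq:moments}
\int\tilde Pg^2\,dx_1=\partial_2y_1,\qquad\int x_1\tilde Pg^2\,dx_1=\partial_2y_2+d_1y_1+d_2y_2.
\end{equation}

Let $r_k=\int x_1^k\tilde R\,dx_1$, and fix a Gevrey bump $\varpi_*(x_2)$ of integral one, supported in $[-s_0,s_0]$. Starting from zero below the support of $\tilde R$ and $\varpi_*$, we solve
\[
\partial_2y_1=r_0-\mu_0(t)\varpi_*,\qquad\partial_2y_2+d_2y_2=r_1-d_1y_1-\mu_1(t)\varpi_*,
\]
where
\[
\mu_0=\int r_0\,dx_2,\qquad\mu_1=\frac{\int E\,(r_1-d_1y_1)\,dx_2}{\int E\,\varpi_*\,dx_2},\qquad E=\exp\int_0^{x_2}d_2\,dx_2'.
\]
With this choice $y_1$ and $y_2$ also vanish above those supports. Since $U\ge c_0\,\mathrm{Id}$, we have $|\partial_t^j\partial^\alpha(g_a,d_a)|\lesssim\ell^{2j+|\alpha|}$, and so $g^2\in\tilde\cS(\eta)$. Set
\[
G^0=\big(\mu_0\varpi(x_1)-\mu_1\varpi'(x_1)\big)\varpi_*(x_2).
\]
By \eqref{eq:moments}, $\tilde R-G^0-\tilde Pg^2$ is orthogonal to $1$ and $x_1$ on each horizontal line. Integrating twice in $x_1$, we obtain
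\[
\tilde R-G^0-\tilde Pg^2=\partial_1^2f,\qquad f\in\tilde\cS(\ell^2\eta).
\]

\emph{Positivity.} Let $b'=-\Delta I_\beta f\in\tilde\cS(\ell^4\eta)$, and let $\Omega_{s+C\delta}$ be the box in which it is localized. Take the cutoff $\chi$ of Lemma~\ref{lem:tails} for the spatial section of this box. Take also a smooth $0\le\zeta(t)\le1$ with $|\zeta'|\lesssim\ell$, which equals one on every cell meeting the box and is supported within distance $\delta$ of its time interval. We define
\[
b=b'+\ell^5\eta\,\zeta\chi^2=\chi^2(\ell^5\eta\,\zeta+b').
\]
The differences $\nabla(\psi-\tilde\psi)$ and $\nabla(\rho-\tilde\rho)$ obey the bounds defining $\cS(\ell^{-2})$, so $(P-\tilde P)g^2\in\cS(\eta/\ell)$. Consequently
\begin{equation}\label{eq:g2}
Pg^2+K_\delta\partial_1b=\tilde R+G+\cS(\eta/\ell),
\end{equation}
where
\[
G=-G^0-(1+\Delta I_{2-\beta}I_\beta)\partial_1^2f+\ell^5\eta\,\zeta K_\delta\partial_1\chi^2.
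\]
This function is localized, and $[G]\lesssim\ell^8\eta\le\lambda\eta$ by Lemma~\ref{lem:tails}.

\emph{Concentration in time.} For the slot $J$ of type $i$ in a cell $\mathcal C$ we set
\[
a_J=\frac{\chi}{\lambda}\left(\frac{\int_{\mathcal C}(\ell^5\eta\,\zeta+b')\,dt}{\partial_1\rho(\cdot,t_J)\int\zeta_J^2e^{-\omega_J\sigma^2}dt}\right)^{1/2}.
\]
On the support of $\chi$ the denominator is comparable to $\tau$. If $\mathcal C$ meets the box, the numerator is $\ell^5\eta\nu^{-1}(1+O(\ell^{-1}))$. Otherwise it is a constant in $[0,\ell^5\eta/\nu]$. In both cases $|\partial^\alpha a_J|\lesssim\theta\ell^{|\alpha|}$, and the two lower bounds in the lemma follow as well.

By \eqref{eq:gauss} and \eqref{eq:bJ}, $b^*$ and $b$ have the same time integral over each cell, for every $x$. Thus the time primitive of $b-b^*$ has size $\ell^5\eta/\nu$, while $b-b^*\in\cS(\ell^5\eta/\nu\tau)$. Since $\nu=\ell^8$, the function $g^3=K_\delta\partial_1\int_0^t(b-b^*)\,dt'$ satisfies
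\begin{equation}\label{eq:g3}
g^3\in\cS^+(\eta\ell^{-2}),\qquad Pg^3=K_\delta\partial_1(b-b^*)+\cS(\eta/\ell).
\end{equation}
Adding \eqref{eq:g1}, \eqref{eq:g2} and \eqref{eq:g3} proves \eqref{eq:mean} with $g=g^1+g^2+g^3$.
\end{proof}

We apply this lemma $p$ times at the same frequency $\lambda$, each time using a new type of slot.

\begin{lemma}\label{lem:inner}
Let $e\in\cS(\lambda^{-N})$ be real. There are a real $h\in\cA^+(\lambda^{-N/2})$ and a localized $G$ with
\[
[G]\lesssim\lambda^{1-N},\qquad\|e+G-\cF(h)\|_1\lesssim\lambda^{-N'}.
\]
Moreover,
\begin{equation}\label{eq:hform}
h=\sum_{i<p}w_i+\cS^+(\lambda^{-N})+\cW^+(\lambda^{4-N}),
\end{equation}
where $w_i$ is a sum of pulses in the slots of type $i$, with amplitudes given by Lemma~\ref{lem:mean} for $\eta=\lambda^{-N}\ell^{-i}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Let $\eta_i=\lambda^{-N}\ell^{-i}$. Starting from $h_0=G_0=0$, we construct $h_i\in\cA^+(\lambda^{-N/2})$ and $G_i$ such that
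\[
R_i:=e+G_i-\cF_*(h_i)\in\cA(\eta_i),
\]
and such that the waves in $h_i$ and $R_i$ lie in slots of type less than $i$.

Write $\eta=\eta_i$ and $R_i=R+W$, where $R$ is the mean. Lemma~\ref{lem:mean} gives $g$, $G$ and $a_J$, with
\[
\theta\le\eta^{1/2},\qquad\lambda^2\theta^2\ell^2\tau=\eta/\ell.
\]
Let $P'$ be the derivative of $\cF_*$ at the mean of $h_i$. By \eqref{eq:multi}, the operator $P'-P$ preserves slots and harmonics and gains a factor $\lambda^{4-N/2}\le1$. Let $w_i$ be the sum of the pulses given by Lemma~\ref{lem:pulse}(b), with $L=N+N'+1$. Then $P'w_i\in\cW(\eta/\ell)$.

In the slots of type $i$ the function $h_i$ equals its mean. Hence the terms of $\cF_*(h_i+w_i)$ which are linear in $w_i$ add up to $P'w_i$. The terms of degree at least three which contain $w_i$ at least twice lie in $\cA(\lambda^{6-N/2}\eta)$. Using Lemma~\ref{lem:pulse}(b) for the remaining term $\cF_2(w_i,w_i)$, we obtain
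\[
\cF_*(h_i+w_i)=\cF_*(h_i)+K_\delta\partial_1b^*+W'+\cA(\eta/\ell),
\]
where $W'\in\cW(\lambda^4\eta)$ consists of the second harmonics.

By Lemma~\ref{lem:pulse}(a) there is a real $w'\in\cW^+(\lambda^4\eta)$, lying in slots of type at most $i$, with $Pw'=W-W'+\cW(\eta/\ell)$. We set
\[
h_{i+1}=h_i+w_i+w'+g,\qquad G_{i+1}=G_i+G.
\]
By \eqref{eq:multi},
\[
\cF_*(h_{i+1})=\cF_*(h_i+w_i)+P(w'+g)+\cA(\lambda^{8-N/2}\eta).
\]
Since $N\ge20$, these identities and \eqref{eq:mean} give $R_{i+1}\in\cA(\eta/\ell)$. This completes the induction.

We take $h=h_p$ and $G=G_p$, so that $R_p\in\cA(\lambda^{-N-N'})$. In the variables $(\lambda x,\lambda t)$ the vector field generating $\Phi_z$ is $O(\lambda^{2-N/2})$ in every norm $\|\cdot\|_m$. The chain rule therefore gives
\begin{equation}\label{eq:comp}
\|f\circ\Phi_z\|_m\lesssim\lambda^m\|f\|_m\quad\text{for all }f,\qquad\|f\circ\Phi_z\|_m\lesssim\lambda^m\eta\quad\text{for }f\in\cA(\eta).
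\end{equation}
By \eqref{eq:taylor} we conclude that $\|\cF(h)-\cF_*(h)\|_1\lesssim\lambda(\lambda^{2-N/2})^{N'+1}\le\lambda^{-N'}$.
\end{proof}

\subsection{The nonlinear iteration}

Lemma~\ref{lem:inner} loses derivatives, and we compensate for this by mollifying. For a triple $(\psi,\rho,e)$ with all norms $\|\cdot\|_m$ finite, we write $X_m=1+\|\psi\|_m+\|\rho\|_m+\|e\|_m$.

\begin{proposition}\label{prop:step}
For each $N\ge20$ there is $\ell_*(N)$ with the following property. Let $\ell\ge\ell_*(N)$ and $s\in[s_0,2s_0]$. Assume that $\psi$ transports $\rho$ and that
\begin{equation}\label{eq:hyp}
\|\psi-\bar\psi\|_5+\|\rho-\bar\rho\|_5\le\eps_0,\qquad\supp e\subset\Omega_s,\qquad\|e\|_1\le\lambda^{-N},\qquad X_M\le\ell^{M/2}.
\end{equation}
Then there is a triple $(\psi',\rho',e')$, depending continuously on $(\psi,\rho,e)$, such that $\psi'$ transports $\rho'$. The functions $\psi'-\psi$, $\rho'-\rho$ and $e'$ are supported in $\Omega_{s'}$, where $s'=s+(\log\log\ell)^{-2}$, and
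\begin{align}
\|\psi'-\psi\|_m+\|\rho'-\rho\|_m&\le\lambda^{m+2-N/2}&&(1\le m\le N),\label{eq:inc}\\
\|e'\|_1&\le\lambda^{-4\kappa(N+1)},\label{eq:err}\\
\big[K(\rho'-\rho)-(\psi'-\psi)+e'-e\big]&\le\lambda^{4-N/2},\label{eq:rem}\\
X_m'&\le C(m,N)\lambda^mX_m&&(m\ge1).\label{eq:high}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $f_\ell$ be the spatial mollification of $f$ at the scale $\ell^{-1}$, with a compactly supported kernel whose moments of orders $1,\dots,M$ vanish. For $f=\psi,\rho,e$ we have
\begin{equation}\label{eq:moll}
\|f-f_\ell\|_N\lesssim\ell^{N-M}X_M\le\lambda^{-N'}.
\end{equation}
The pair $(\psi_\ell,\rho_\ell)$ satisfies \eqref{eq:standing}, and $e_\ell\in\cS(\lambda^{-N})$. Let $h$ and $G$ be given by Lemma~\ref{lem:inner} for these data. We deform the original pair $(\psi,\rho)$ by \eqref{eq:deform}, and set
\[
e'=e+G-K_\delta(\rho'-\rho)+(\psi'-\psi).
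\]
The assertions on transport and supports follow, because $C\delta\le(\log\log\ell)^{-2}$ for large $\ell$.

Replacing $(\psi,\rho)$ by $(\psi_\ell,\rho_\ell)$ changes each of the increments $\psi'-\psi$ and $\rho'-\rho$ by a term $(f-f_\ell)\circ\Phi_1-(f-f_\ell)$. By \eqref{eq:comp} and \eqref{eq:moll}, this term is $O(\lambda^{m-N'})$ in $\|\cdot\|_m$ for $m\le N$. It is $O(\lambda^{-N'})$ in $\|\cdot\|_1$, since the first derivatives of $\Phi_1$ are bounded. Hence $\|e'\|_1\lesssim\lambda^{-N'}$, which gives \eqref{eq:err}.

For the mollified pair the increments are integrals over $z$ of functions $f\circ\Phi_z$, with $f=-D_th$ and $f=\{h,\rho_\ell\}$. Both lie in $\cA(\lambda^{1-N/2})$, so \eqref{eq:comp} yields \eqref{eq:inc}. The function in \eqref{eq:rem} equals
\begin{equation}\label{eq:remform}
G+(K-K_\delta)(\rho'-\rho),
\end{equation}
and its bound follows from Lemma~\ref{lem:tails} and \eqref{eq:inc} with $m=1$. Estimate \eqref{eq:high} follows from \eqref{eq:deform}, \eqref{eq:comp} and the definition of $e'$.

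It remains to check continuity. All cutoffs and all numbers of repetitions depend only on $\ell$, $N$ and $s$. The construction is thus a fixed finite composition of continuous operations: convolutions, products, derivatives in $x$, solutions of transport and ordinary differential equations, and inverses and square roots of quantities bounded below. Each term of $h$ is built from time-mollified functions, explicit Gaussians or solutions of equations in $t$. So $\partial_th$ also depends continuously on the data.
\end{proof}

Fix $\eps_1\in(0,1]$ so small that $\|\psi^F-\bar\psi\|_5+\|\rho^F-\bar\rho\|_5\le\eps_0/2$ for all $F$ in
\[
\cK=\{F\text{ real}:[F]\le\eps_1\}.
\]
By the Arzel\`a--Ascoli theorem, the convex set $\cK$ is compact in $C([0,T];C^\infty(\TT^2))$. Iterating Proposition~\ref{prop:step}, we now obtain a smooth perturbation of $(\psi^F,\rho^F)$ which is supported in the box, and which changes the constitutive law only by a small Gevrey function.

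\begin{proposition}\label{prop:burst}
Let $m\ge5$ and $\eps>0$. There is a continuous map $F\mapsto(\psi^\sharp,\rho^\sharp)$ on $\cK$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $\psi^\sharp$ and $\rho^\sharp$ are supported in $\Omega_{2s_0}$, all their norms $\|\cdot\|_{m'}$ are finite, and $\psi^F+\psi^\sharp$ transports $\rho^F+\rho^\sharp$.
\item[(ii)] With $G^\sharp=K\rho^\sharp-\psi^\sharp$, we have $\|\psi^\sharp\|_m+\|\rho^\sharp\|_m+[G^\sharp]\le\eps$.
\item[(iii)] There are $k^\sharp\in\ZZ^2$ and $t^\sharp$, independent of $F$, with $|t^\sharp-t_*|\le s_0$ and $|\hat{\rho^\sharp}(k^\sharp,t^\sharp)|>2C_0e^{-|k^\sharp|^\gamma/2}$.
\item[(iv)] With $\Psi$ as in Lemma~\ref{lem:nondeg}, we have $\sup_t\|G^\sharp\|_{\cG}^2<\eps\,|\iint G^\sharp\Psi\,dx\,dt|$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:burst}]
Let $N_0=2m+20$ and let $\ell_0$ be large. We set
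\[
\lambda_q=\ell_q^\kappa,\qquad\ell_{q+1}=\lambda_q^4,\qquad s_{q+1}=s_q+(\log\log\ell_q)^{-2}.
\]
Since $\log\log\ell_q=\log\log\ell_0+q\log(4\kappa)$, all $s_q$ lie in $[s_0,2s_0]$ when $\ell_0$ is large. Starting from $(\psi^F,\rho^F,0)$, we apply Proposition~\ref{prop:step} with the parameters $(\ell_q,N_q,s_q)$, where $N_{q+1}\in\{N_q,N_q+1\}$ is chosen below.

The first condition in \eqref{eq:hyp} persists, since by \eqref{eq:inc} the increments add up to at most $\sum_q\lambda_q^{-8}$ in $\|\cdot\|_m$. The second persists by the choice of $s_q$. The third holds for either value of $N_{q+1}$, by \eqref{eq:err} and $\lambda_{q+1}=\lambda_q^{4\kappa}$.

We turn to the fourth condition. For each $n$ the initial value of $X_n$ is bounded uniformly on $\cK$. So \eqref{eq:high} gives bounds $X_n\le\ell_q^{y_q(n)}$ after $q$ steps, independent of $F$, with
\[
y_{q+1}(n)=\frac n4+\frac{y_q(n)}{4\kappa}+\frac{\log C(n,N_q)}{\log\ell_{q+1}}.
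\]
For $n=M(N_0)$ and large $\ell_0$ we have $y_0(n)\le n/2$. Suppose that $N_q=N$ is kept fixed from some step on. After increasing $\ell_*(N)$ once and for all, the recursion preserves the inequality $y_q(n)\le n/2$ for $n=M(N)$. It also implies this inequality for $n=M(N+1)$ and all large $q$. We raise $N$ by one at the first later step at which the latter inequality holds and $\ell_q\ge\ell_*(N+1)$. This defines a sequence $N_q\to\infty$, independent of $F$, along which \eqref{eq:hyp} always holds.

Because $N_q\to\infty$, \eqref{eq:inc} shows that the increments are summable in every norm $\|\cdot\|_{m'}$, uniformly on $\cK$. Let $\psi^\sharp$ and $\rho^\sharp$ be their sums, which then depend continuously on $F$. The errors $e$ start at zero and tend to zero, so $G^\sharp$ is the sum of the functions in \eqref{eq:rem}. This proves (i) and (ii) for large $\ell_0$.

Properties (iii) and (iv) come from the first step. Let $\ell,\lambda,N,h$ refer to that step, and let $(\psi,\rho)$ now be the mollification of $(\psi^F,\rho^F)$. All its norms $\|\cdot\|_{m'}$ are bounded independently of $\ell$. The later steps and the mollification contribute $O(\lambda^{-2N})$ to $\rho^\sharp$ and $G^\sharp$. The operator $K$ is bounded on $L^\infty(\TT^2)$, so Taylor's formula and \eqref{eq:hform} give, in $L^\infty$,
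\begin{align}
\rho^\sharp&=\{h,\rho\}+O(\lambda^{4-N}),\label{eq:first1}\\
G^\sharp&=D_th+K\{h,\rho\}+\frac12\sum_{i<p}\Big(\{w_i,D_tw_i\}+K\{w_i,\{w_i,\rho\}\}\Big)+O(\lambda^{8-3N/2}).\label{eq:first2}
\end{align}

Let $J$ be the slot of type $0$ in a cell containing $t_*$, and take $t^\sharp=t_J$ and $k^\sharp=(0,\lambda)$. In this slot $h=w_0+\cA(\lambda^{4-N})$, and $\phi=x_2$ at time $t^\sharp$. We use \eqref{eq:first1}, integrating by parts once in the term containing $e^{-2i\lambda x_2}$, and find
\[
\hat{\rho^\sharp}(k^\sharp,t^\sharp)=-\frac{i\lambda}{4\pi^2}\int a_J\,\partial_1\rho\,dx+O(\lambda\theta\tau\ell+\lambda^{5-N}).
\]
By Lemmas~\ref{lem:nondeg} and~\ref{lem:mean} the modulus of this number is $\gtrsim\lambda\theta\ge\lambda^{-N/2}$. This proves (iii).

For (iv) we observe that waves are negligible against smooth functions. Indeed, with $V=A\nabla\phi/(in\lambda|\nabla\phi|^2)$ we have
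\[
Ae^{in\lambda\phi}=\nabla\cdot(Ve^{in\lambda\phi})-(\nabla\cdot V)e^{in\lambda\phi}.
\]
By iteration, every element of $\cW(1)$ has the form $\sum_{|\alpha|\le L}\partial^\alpha W_\alpha$ with $W_\alpha=O((\ell/\lambda)^L)$, for any $L$. It then follows from \eqref{eq:remform}, \eqref{eq:first1}, Lemma~\ref{lem:tails}, and \eqref{eq:rem} for the later steps, that
\[
\sup_t\|G^\sharp\|_{\cG}\lesssim\lambda^{5-N}.
\]
We now test \eqref{eq:first2} against $\Psi$. In the linear terms we integrate by parts. They contribute $O(\lambda^{-N})$, which is the size of the mean of $h$. For the quadratic terms we use Lemma~\ref{lem:pulse}(b). If $b_i^*\ge0$ is the function $b^*$ associated with $w_i$, we obtain
\[
-\iint G^\sharp\Psi\,dx\,dt=\sum_{i<p}\iint b_i^*\,Q\Psi\,dx\,dt+O(\lambda^{-N})\gtrsim\ell^5\lambda^{-N},
\]
since $Q\Psi\ge c_0$ on the box. As $N\ge20$, (iv) holds for large $\ell_0$.
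\end{proof}

\subsection{Removal of the Gevrey remainder}\label{sec:fixed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $m\ge5$ and $\eps\le\eps_1$. For (a), choose a box $\Omega_{3s_0}$ whose time interval lies in $(t_0,t_1)$, and apply Proposition~\ref{prop:burst}. The map $F\mapsto G^\sharp$ is continuous from $\cK$ to $\cK$. By the Schauder--Tychonoff theorem it has a fixed point $F$. The density $\rho=\rho^F+\rho^\sharp$ is then transported by
\[
\psi^F+\psi^\sharp=K\rho^F+F+K\rho^\sharp-G^\sharp=K\rho.
\]
Thus $\rho\in C([0,T];C^\infty(\TT^2))$ solves \eqref{SIPM}, and the equation shows that it is also smooth in time. Both $\rho^\sharp$ and $F=G^\sharp$ vanish for $t\notin(t_0,t_1)$. Hence $\rho=\bar\rho$ on $[0,t_0]$ and $\rho=\rho^F$ on $[t_1,T]$.

The difference $d=\rho^F-\bar\rho$ solves
\[
\partial_td+\{\bar\psi,d\}+\{Kd,\bar\rho\}=-\{F,\bar\rho\}-\{Kd+F,d\}.
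\]
We pair this equation with $\Theta$ and use \eqref{eq:gevrey} and \eqref{eq:adjoint}. For $t\ge t_1$ we obtain
\[
\Big|\int d(x,t)\Theta(x,t)\,dx+\iint F\Psi\,dx\,dt'\Big|\le C\sup_{t'}\|F\|_{\cG}^2,
\]
where $C$ depends only on $\beta$ and $\rho_0$. If $C\eps\le1$, property (iv) implies that $d(\cdot,t)\ne0$. This proves (a).

For (b), choose boxes indexed by $j\ge1$, whose time intervals are disjoint, lie in $(t_0,t_1)$ and converge to $t_0$. In the $j$th box apply Proposition~\ref{prop:burst} with the parameters $m+j$ and $2^{-j}\eps$. For each set $S$ of positive integers, the map $F\mapsto\sum_{j\in S}G_j^\sharp$ is continuous from $\cK$ to $\cK$. Let $F$ be a fixed point, and put
\[
\rho_S=\rho^F+\sum_{j\in S}\rho_j^\sharp.
\]
The series converges in every norm $\|\cdot\|_{m'}$. Since the boxes are disjoint, $\rho_S$ is transported by $\psi^F+\sum_{j\in S}\psi_j^\sharp=K\rho_S$. As before, $\rho_S$ is a smooth solution of \eqref{SIPM} which equals $\bar\rho$ on $[0,t_0]$. By \eqref{eq:gevrey} and (iii),
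\[
|\hat{\rho_S}(k_j^\sharp,t_j^\sharp)|>C_0e^{-|k_j^\sharp|^\gamma/2}\quad\text{if and only if}\quad j\in S.
\]
Therefore $\rho_S$ and $\rho_{S'}$ can agree on an interval $[t_0,t']$ only if $S$ and $S'$ differ by a finite set. There is a continuum of sets no two of which differ by a finite set, and (b) follows.

In both cases \eqref{eq:gevrey} and (ii) give $\|\rho-\bar\rho\|_m\le(1+C_m)\eps$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Uniqueness of smooth solutions with stratified data}\label{sec:unique}

A stratified density is at rest, so the flow does not turn wave vectors and there are no pulses. The linearized operator may still have arbitrarily large eigenvalues, as in~\cite{FGSV}. However, it becomes symmetric after a change of unknown, and this is enough for uniqueness.

\begin{theorem}\label{thm:unique}
Let $0<\beta\le2$, and let $\rho_0=\rho_0(x_2)$ be smooth. If $\rho\in C^\infty(\TT^2\times[0,T])$ solves \eqref{SIPM}, then $\rho(\cdot,t)=\rho_0$ for all $t\in[0,T]$.
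\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Here $\|\cdot\|$ is the $L^2(\TT^2)$ norm, and constants may depend on $\rho$. Let $d=\rho-\rho_0$ and $u=Q^{1/2}d$. Since $K\rho_0=0$, we have $v_2=-Qd$. Hence
\[
\partial_tu-Su=f,\qquad S=Q^{1/2}\rho_0'\,Q^{1/2},\qquad f=-Q^{1/2}(\vv\cdot\nabla d).
\]
The operator $S$ is symmetric on smooth functions and does not depend on time. From $|\hat\vv(k)|=|k|^{\beta/2}|\hat u(k)|$ and interpolation we get
\[
\|\vv\|_{H^3}\lesssim\|u\|_{H^4}\le\|u\|^{1/2}\|u\|_{H^8}^{1/2}\lesssim\|u\|^{1/2}.
\]
Since $d=-\int_0^t\vv\cdot\nabla\rho\,dt'$, it follows that
\begin{equation}\label{eq:f}
\|f(t)\|\lesssim\|\vv\|_{H^3}\|d\|_{H^3}\lesssim\|u(t)\|^{1/2}\int_0^t\|u\|^{1/2}dt'\lesssim\|u(t)\|+\int_0^t\|u\|\,dt'.
\end{equation}

Let $\mu>0$, $E(t)=e^{\mu(T-t)^2}$ and $B=2\mu(T-t)-S$. Suppose that $z$ is smooth and vanishes at $t=0$ and $t=T$, and put $y=Ez$. Then
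\begin{equation}\label{eq:carleman}
\int_0^TE^2\|\partial_tz-Sz\|^2dt=\int_0^T\|\partial_ty+By\|^2dt\ge2\int_0^T(\partial_ty,By)\,dt=2\mu\int_0^TE^2\|z\|^2dt.
\end{equation}
Fix $T'<T$ and take $z=\zeta(t)u$, where $\zeta=1$ on $[0,T']$ and $\zeta(T)=0$. Because $E$ is decreasing, $E(t)\int_0^t\|u\|\,dt'\le\int_0^tE\|u\|\,dt'$. So \eqref{eq:f} and \eqref{eq:carleman} give
\[
2\mu\int_0^{T'}E^2\|u\|^2dt\le C\int_0^{T'}E^2\|u\|^2dt+CE(T')^2,
\]
with $C$ independent of $\mu$. For $\mu\ge C$ this implies $\int_0^{T'}\|u\|^2dt\le C/\mu$. Letting $\mu\to\infty$ and then $T'\to T$, we find $u=0$. Hence $\vv=0$ and $\rho=\rho_0$.
\end{proof}

\appendix

\section{Proof of the Gevrey-class and kernel estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:gevrey}]
We use the energy method with a decreasing radius, as in~\cite{LO,FSW}. For $1/2\le R\le1$ let $w(k)=\langle k\rangle^me^{R\langle k\rangle^\gamma}$ and $|f|_m=\|w\hat f\|_{\ell^2}$, with inner product $(\cdot,\cdot)_m$. For $k=j+l$, the mean value theorem and the inequality $\langle k\rangle^\gamma\le\langle j\rangle^\gamma+\langle l\rangle^\gamma$ give
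\[
|w(k)-w(l)|\,|j|\,|l|\lesssim
\begin{cases}
|j|^2e^{R\langle j\rangle^\gamma}\langle k\rangle^{\gamma/2}\langle l\rangle^{\gamma/2}w(l),&|j|\le|l|/2,\\
\langle j\rangle^{1-\gamma/2}w(j)\langle k\rangle^{\gamma/2}\langle l\rangle^{1+\gamma/2}e^{R\langle l\rangle^\gamma},&|j|>|l|/2.
\end{cases}
\]
The operator $\{u,\cdot\}$ is antisymmetric in $L^2$. Hence Young's inequality yields, for $m\in\{4,6\}$,
\begin{equation}\label{eq:tri}
|(\{u,f\},f)_m|\lesssim\big(|u|_{m+1-\gamma}|f|_{m+\gamma/2}+|u|_{m+1-\gamma/2}|f|_m\big)|f|_{m+\gamma/2}.
\end{equation}
Let $R=1-at$. Since $K$ has order $\beta-1<\gamma-1$ and $|F|_7\lesssim1$, we obtain
\[
\frac12\frac d{dt}|\rho|_6^2+a|\rho|_{6+\gamma/2}^2\le C(1+|\rho|_6)|\rho|_{6+\gamma/2}^2.
\]
The initial norm is finite because $\rho_0$ is analytic. For large $a$ the norm $|\rho|_6$ is thus non-increasing on $[0,T]$, where $T=1/(2a)$. The same estimate holds for the Galerkin approximations, and compactness gives a solution $\rho^F$ obeying the first bound in \eqref{eq:gevrey}.

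The difference $d=\rho^F-\rho^{F'}$ solves
\[
\partial_td+\{\psi^F,d\}+\{Kd+F-F',\rho^{F'}\}=0.
\]
The product estimate $|fg|_m\lesssim|f|_m|g|_5$, valid for $0\le m\le5$, implies
\begin{equation}\label{eq:prod}
|\{Kd,\rho\}|_{4-\gamma/2}+|K\{\rho,d\}|_{4-\gamma/2}\lesssim|\rho|_6|d|_{4+\gamma/2}.
\end{equation}
For large $a$, \eqref{eq:tri} and \eqref{eq:prod} give
\[
|d(t)|_4\lesssim\int_0^t|F-F'|_5\,dt'.
\]
On the set $[F]\le1$, uniform convergence implies convergence in $\sup_t|\cdot|_5$. This proves continuous dependence, and also the assertion about $[0,t_0]$. The second bound in \eqref{eq:gevrey} follows by taking $F'=0$ and using the equation for $\partial_td$. Finally, \eqref{eq:tri} and \eqref{eq:prod} show that $|\Theta|_4$ is non-increasing for the Galerkin approximations of \eqref{eq:adjoint}, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
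By scaling, the symbol of $I_a$ is $|\xi|^{-a}(1-\vartheta_a(\delta\xi))$, where $|\xi|^{-a}\vartheta_a(\xi)$ is the Fourier transform of $c_a|x|^{a-2}(1-\chi_0(x))$. The derivatives of order $n\ge3$ of the latter function have $L^1$ norm at most $C^nn!^{1/\gamma'}$. A bound of the same form holds after multiplication by $x^\alpha$, for $n\ge|\alpha|+3$. Optimizing in $n$, we find
\begin{equation}\label{eq:theta}
|\partial^\alpha\vartheta_a(\xi)|\le C_\alpha e^{-c_\alpha|\xi|^{\gamma'}}\qquad(|\xi|\ge1).
\end{equation}
Also, $\vartheta_a$ is bounded near the origin, because $|x|^{a-2}\chi_0$ is integrable. The symbols of $K-K_\delta$ and $1+\Delta I_{2-\beta}I_\beta$ are therefore $O(e^{-c|\delta k|^{\gamma'}})$ on $\ZZ^2$. The first assertion follows from
\begin{equation}\label{eq:sup}
\sup_k\langle k\rangle^ne^{2\langle k\rangle^\gamma-c|\delta k|^{\gamma'}}\le C_n\exp(C\delta^{-C})\lesssim\ell,
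\end{equation}
which holds since $\gamma<\gamma'$ and $\delta^{-1}=(\log\log\ell)^3$.

For the second assertion, convolve the indicator function of the $\delta/2$-neighborhood of the rectangle with a Gevrey bump of integral one, rescaled to have radius $\delta/2$. The derivatives of order $n$ of $\chi$ and $\chi^2$ are bounded by $C^{n+1}\delta^{-n}n!^{1/\gamma'}$. So the Fourier coefficients of $\chi^2$ are $O(e^{-c|\delta k|^{\gamma'}})$, and \eqref{eq:sup} applies again.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wkb}]
The kernel $k_\delta$ of $K_\delta$ satisfies $|\partial^\alpha k_\delta(y)|\lesssim|y|^{-1-\beta-|\alpha|}$. For $0\le z\le1$ we put
\[
U(z)=\int k_\delta(y)A(x-zy)e^{in\lambda\varphi_z(x,y)}dy,\qquad\varphi_z(x,y)=-\int_0^1y\cdot\nabla\phi(x-zz'y)\,dz'.
\]
Then $U(1)=e^{-in\lambda\phi}K_\delta(Ae^{in\lambda\phi})$, and
\[
U(0)=K(n\lambda\nabla\phi)\big(1-\vartheta_{2-\beta}(\delta n\lambda\nabla\phi)\big)A.
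\]
By \eqref{eq:theta}, the term containing $\vartheta_{2-\beta}$ lies in $\cS_J(\lambda^{-L}\eta)$ for every $L$. It remains to estimate $\partial_zU$.

We split $k_\delta$ into smooth dyadic pieces supported in $|y|\approx d$, with $d\lesssim\delta$. On such a piece, \eqref{eq:phase} shows that $\partial_t^j\partial_x^\alpha\partial_z$ of the integrand, for $j\le1$, equals $e^{in\lambda\varphi_z}$ times an amplitude of size
\[
d^{-1-\beta}\cdot\ell d\,(1+\lambda d)^{1+j+|\alpha|}\cdot\eta\,\tau^{-j}\ell^{|\alpha|}\langle\sigma\rangle^{-L}.
\]
Each derivative of this amplitude in $y$ costs a factor $d^{-1}+\ell$. The gradient $\nabla_y\varphi_z=-\nabla\phi(x-zy)$ has length at least $1/2$, and each of its derivatives costs a factor $\ell$. When $\lambda d\ge1$, an integration by parts in $y$ thus gains $(d^{-1}+\ell)/\lambda\lesssim(\lambda d)^{-1/2}$. After sufficiently many integrations by parts we obtain
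\[
|\partial_t^j\partial_x^\alpha\partial_zU|\lesssim\eta\,\tau^{-j}\ell^{|\alpha|}\langle\sigma\rangle^{-L}\sum_{d\text{ dyadic}}\frac{\ell\,d^{2-\beta}}{(1+\lambda d)^3}\lesssim\lambda^{\beta-2}\ell\eta\,\tau^{-j}\ell^{|\alpha|}\langle\sigma\rangle^{-L}.
\]
Since $U(z)$ is localized and vanishes for $t\notin J$, integration in $z$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing, arXiv:2609.16470.

\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, Generalized surface quasi-geostrophic equations with singular velocities, \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{CDP} A. Cheskidov, M. Dai and S. Palasek, Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations, arXiv:2511.09556.

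\bibitem{CL} A. Cheskidov and X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, \emph{Invent. Math.} 229 (2022).

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{CFG} D. C\'ordoba, D. Faraco and F. Gancedo, Lack of uniqueness for weak solutions of the incompressible porous media equation, \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{CGO} D. C\'ordoba, F. Gancedo and R. Orive, Analytical behavior of two-dimensional incompressible flow in porous media, \emph{J. Math. Phys.} 48 (2007).

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.

\bibitem{Dai} M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).

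\bibitem{FGSV} S. Friedlander, F. Gancedo, W. Sun and V. Vicol, On a singular incompressible porous media equation, \emph{J. Math. Phys.} 53 (2012); arXiv:1203.0990.

\bibitem{FSW} S. Friedlander, A. Suen and F. Wang, Ill/well-posedness of non-diffusive active scalar equations with physical applications, arXiv:2212.01835.

\bibitem{FV} S. Friedlander and V. Vicol, On the ill/well-posedness and nonlinear instability of the magneto-geostrophic equations, \emph{Nonlinearity} 24 (2011).

\bibitem{Hormander60} L. H\"ormander, Differential equations without solutions, \emph{Math. Ann.} 140 (1960).

\bibitem{Hormander00} L. H\"ormander, A counterexample of Gevrey class to the uniqueness of the Cauchy problem, \emph{Math. Res. Lett.} 7 (2000).

\bibitem{IV} P. Isett and V. Vicol, H\"older continuous solutions of active scalar equations, \emph{Ann. PDE} 1 (2015).

\bibitem{Kallen} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978).

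\bibitem{LO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, \emph{J. Differential Equations} 133 (1997).

\bibitem{Metivier} G. M\'etivier, Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems, \emph{Invent. Math.} 112 (1993).

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).

\bibitem{OpenAI} OpenAI, Finite time blowup for Navier--Stokes, preprint, 2026.

\bibitem{Shvydkoy} R. Shvydkoy, Convex integration for a class of active scalar equations, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{Zheng} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.

\end{thebibliography}

\end{document}
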